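\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{A Weyl law for the scattering resonances of arbitrary radial potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The counting function of the resonances of $-\Delta+V$ in $\R^d$, $d\ge2$, is shown to satisfy $N_V(r)\sim c_da^dr^d$ for every bounded radial potential whose support has radius $a>0$. Nothing is assumed about the sign, the smoothness or the rate of vanishing of $V$. In even dimensions the formula holds on each nonphysical sheet. This proves the radial case of the conjectured lower bound of order $r^d$, with the sharp constant.

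The proof uses a Neumann series of Bessel functions for the partial wave amplitudes. Its first coefficient is studied with a transmutation operator at zero energy and the Paley--Wiener theorem.

The same law is obtained for potentials which are arbitrary inside a ball and are radial, of one sign and not too flat in a thin outer layer.
\end{abstract}

\section{Introduction}

We consider the equation
\begin{equation}\label{I1}
-\Delta u+V(\bx)u=\omega^2u,\qquad \bx\in\R^d,\quad d\ge2,
\end{equation}
where $V$ is bounded, complex-valued and compactly supported. The cut-off resolvent of $-\Delta+V$ continues meromorphically from $\im\omega>0$ to the plane if $d$ is odd, and to the logarithmic cover if $d$ is even. Its poles are the resonances (see \cite{DZ}). Put $m=1$ if $d$ is odd, and fix any integer $m\ne0$ if $d$ is even. Let $N_V(r)$ be the number of resonances, with multiplicities, such that
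\[
1\le|\omega|\le r,\qquad m\pi<\arg\omega<(m+1)\pi .
\]
For odd $d$ this differs by a bounded amount from the number of all poles in $|\omega|\le r$.

Our main result, Theorem \ref{ThMain}, concerns an arbitrary nonzero radial potential $V(\bx)=q(|\bx|)$. If $a$ is the largest point of the essential support of $q$, then
\begin{equation}\label{I2}
N_V(r)=c_d\,a^dr^d+o(r^d),\qquad r\to\infty,
\end{equation}
where
\begin{equation}\label{cd}
c_d=\frac{2d}{\pi(d-2)!}\int_{\im z>0}
\left[\log\left|\frac{z\,e^{\sqrt{1-z^2}}}{1+\sqrt{1-z^2}}\right|\right]_+\frac{dA(z)}{|z|^{d+2}}>0
\end{equation}
and $dA$ is the area measure. Theorem \ref{ThLayer} extends \eqref{I2} to a class of potentials with an arbitrary nonradial interior.

On the line, the leading term of the counting function is determined by the convex hull of the support for every potential \cite{Z87,Froese,Simon00}. In higher dimensions the upper bound $O(r^d)$ is due to Zworski \cite{Z89b} for odd $d$ and to Vodev \cite{Vodev} for even $d$. It is conjectured that in odd dimensions every nonzero real potential attains the order $r^d$; see \cite{Z17}. The known general lower bounds are much weaker. They give infinitely many resonances under mild regularity assumptions \cite{SZ}, $\limsup N_V(r)/r>0$ for smooth potentials \cite{SaB}, and the order $r^{d-1}$ for certain potentials of one sign \cite{Vasy}. There are complex nonradial potentials with no resonances at all \cite{C06}.

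The closest earlier result is that of Zworski \cite{Z89a}. He proved \eqref{I2} for odd $d$ and real $q\in C^2[0,a]$ with $q(a)\ne0$, that is, for potentials with a jump at the boundary. Stefanov \cite{Stefanov} identified the constant and showed that it gives an upper bound for all potentials supported in the ball. Maximal order of growth holds for generic potentials \cite{C05,CH05,CH10} and, in even dimensions, for potentials of fixed sign \cite{C15}. Weyl-type laws are known for generic members of holomorphic families \cite{C12,DV,DN} and for random semiclassical perturbations \cite{Sj}. These generic results do not apply to a prescribed potential. To our knowledge \eqref{I2} was not known for any $V\in C_c^\infty(\R^d)$, and the lower bound of order $r^d$ was open for general radial potentials. We do not prove the conjecture for arbitrary nonradial potentials.

The difficulty is that a flat or oscillating potential supplies no leading boundary term from which the resonances could be located. We avoid the need for such a term by working at zero energy. One step of the proof uses a series modelled on that of Kravchenko, Torba and Castillo-P\'erez \cite{KTC}. They write the regular solution of a perturbed Bessel equation, through transmutation operators and the Paley--Wiener theorem, in terms of the Fourier transform of a compactly supported kernel. Expanding the kernel in orthogonal polynomials gives a Neumann series of Bessel functions, valid uniformly in $\omega$, whose coefficients are computed from the solution at $\omega=0$.

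We apply this construction to the partial wave amplitude and let the Bessel order $\nu$ grow. The series then starts at the order $2\nu$, and this yields an upper bound of the type used in \cite{Stefanov}. Its first coefficient is a Laplace transform in $\nu$, and is not exponentially small for almost all $\nu$. So the upper bound is attained at $\omega=0$ on the exponential scale, and the maximum principle shows that it is attained almost everywhere. Propagating extremal growth by subharmonicity is an idea of Christiansen \cite{C05,C12}, who uses it in a parameter of the potential. Here it is used in $\omega$, for a fixed potential.

\section{Resonances as zeros of a determinant}

After a dilation we may assume that $a=1$, so that $V$ vanishes outside the unit ball $\mathbb B$. Constants $C,c>0$ may depend on $V$, $d$, $m$ and on fixed compact sets, but not on $\nu$, $\omega$ or $r$. We write $\C_+$ for the open upper half-plane and $x=|\bx|$.

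For $\nu\ge0$ and $\omega\neq0$ define
\[
\Phi_\nu(\omega)=\re\sqrt{\nu^2-\omega^2}+\nu\log\left|\frac{\omega}{\nu+\sqrt{\nu^2-\omega^2}}\right|,
\]
where the root has nonnegative real part. This function is harmonic in $\C_+$ and homogeneous of degree one in $(\nu,\omega)$. The bracket in \eqref{cd} is $[\Phi_1(z)]_+$. Differentiation gives
\begin{equation}\label{Phi}
\begin{split}
\partial_x\Phi_\nu(x\omega)&=x^{-1}\re\sqrt{\nu^2-x^2\omega^2}\ge|\im\omega|,\\
\partial_\nu\Phi_\nu(\omega)&=\log\left|\frac{\omega}{\nu+\sqrt{\nu^2-\omega^2}}\right|\le\min\Bigl\{0,\log\frac{|\omega|}{\nu}\Bigr\}.
\end{split}
\end{equation}
In particular $\Phi_\nu\le\Phi_0=|\im\omega|$. Directly from the definition, $\Phi_\nu(\omega)\le-\nu$ when $\nu\ge10|\omega|$.

We shall use the following form of compactness \cite[Theorem 4.1.9]{Hor}. Let $v_j$ be subharmonic and locally uniformly bounded above in a domain. Then either $v_j\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $v$, and along it $\limsup v_j\le v$ at every point. Consequently, for such sequences, local convergence in measure to a finite function implies convergence in $L^1_{\rm loc}$.

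Let $\cL=\{d/2-1,\ d/2,\ d/2+1,\dots\}$. Note that $2\nu$ is an integer for $\nu\in\cL$. Let $Y_\alpha$ be a real orthonormal basis of spherical harmonics. To a harmonic of degree $l$ we attach the order $\nu=l+d/2-1$. Each order occurs $\mu_\nu=\frac{2\nu^{d-2}}{(d-2)!}(1+o(1))$ times. The functions
\[
e_\alpha(\bx)=x^{1-d/2}J_\nu(\omega x)Y_\alpha(\bx/x),\qquad 0\le\arg\omega\le\pi,
\]
are orthogonal in $L^2(\mathbb B)$. The classical bound $|J_\nu(w)|\le e^{|\im w|}\min\{1,|w/2|^\nu/\Gamma(\nu+1)\}$ gives
\begin{equation}\label{ealpha}
\|e_\alpha\|\le e^{\im\omega},\qquad\text{and}\qquad \|e_\alpha\|\le e^{-\nu}\quad\text{if }\nu\ge10|\omega|.
\end{equation}
Let $\cE:\ell^2\to L^2(\mathbb B)$ send the basis vectors to the $e_\alpha$, and let $\cE^t$ be its transpose (without conjugation).

Let $\cR(\omega)$ be the free resolvent, regarded as an operator in $L^2(\mathbb B)$. It satisfies $\|\cR(\omega)\|\le C/|\omega|$ for $\im\omega\ge0$, $|\omega|\ge1$ \cite{Agmon}. Its kernel is
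\[
\frac{i\pi}2\sum_\alpha(xx')^{1-d/2}J_\nu(\omega\min(x,x'))\,H^{(1)}_\nu(\omega\max(x,x'))\,Y_\alpha(\bx/x)Y_\alpha(\bx'/x').
\]
The continuation formulas \cite[\S3.62]{Watson} show that
\begin{equation}\label{cont}
\cR(e^{im\pi}\omega)=\cR(\omega)-i\pi m\,\cE\cE^t .
\end{equation}
Put $\Sigma=\{\im\omega\ge0,\ |\omega|\ge r_0\}$ with $r_0\ge1$ large. On $\Sigma$ the operator $T_V=V(I+\cR V)^{-1}$ is uniformly bounded. Define
\[
s_V(\omega)=\det\bigl(I-i\pi m\,\cE^tT_V\cE\bigr).
\]
By \eqref{cont}, $s_V$ is the determinant of $(I+\cR(\omega)V)^{-1}(I+\cR(e^{im\pi}\omega)V)$. It is standard that for $\omega\in\Sigma$ the multiplicity of $e^{im\pi}\omega$ as a resonance equals the order of $\omega$ as a zero of $s_V$. See \cite[Chap.~3]{DZ} for odd $d$ and \cite{CH10,CH16} for even $d$.

The singular values of $\cE$ are the numbers $\|e_\alpha\|$. Hence Weyl's inequality and \eqref{ealpha} give
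\begin{equation}\label{sup}
\log|s_V(\omega)|\le C|\omega|^d,\qquad\omega\in\Sigma .
\end{equation}
For real $\omega$, formula \eqref{cont} with $m=1$ gives $\|\cE\|^2\le C/|\omega|$. By \eqref{ealpha}, the squared Hilbert--Schmidt norm of $\cE$ is then at most $C|\omega|^{d-1}$. Increasing $r_0$, we obtain
\begin{equation}\label{real}
\|\pi m\,\cE^tT_V\cE\|\le\tfrac12,\qquad \log s_V(\omega)=O(|\omega|^{d-1}),\qquad \omega\in\Sigma\cap\R,
\end{equation}
for a continuous branch of the logarithm on each half-line. We also choose $r_0$ so that $s_V$ has no zeros on $\partial\Sigma$.

\begin{lemma}\label{LemJensen}
Let $f$ be analytic near $\Sigma$ and nonzero on $\partial\Sigma$. Let $n_f(t)$ be the number of its zeros in $\Sigma$ with $|\omega|\le t$. Take a branch of $\log f$ continuous along $\partial\Sigma$, and let $L(r)$ be the maximum of $|\log f|$ on $\partial\Sigma\cap\{|\omega|\le r\}$. Then for $r\ge2r_0$
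\[
\int_{r_0}^r\frac{n_f(t)}t\,dt=\frac1{2\pi}\int_0^\pi\log|f(re^{i\theta})|\,d\theta+O(L(r)\log r),
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
If $f$ has no zeros of modulus $t$, the argument principle and the Cauchy--Riemann equations give
\[
2\pi n_f(t)=t\frac{d}{dt}\int_0^\pi\log|f(te^{i\theta})|\,d\theta+\arg f(t)-\arg f(-t).
\]
Divide by $t$ and integrate.
\end{proof}

Define
\[
h_d(z)=\frac4{(d-2)!}\int_0^\infty s^{d-2}[\Phi_s(z)]_+\,ds .
\]
This function is homogeneous of degree $d$, and the substitution $s=1/t$ shows that $c_d=\frac d{2\pi}\int_0^\pi h_d(e^{i\theta})\,d\theta$.

\begin{proposition}\label{PropCount}
Suppose that, as $r\to\infty$,
\begin{equation}\label{limit}
r^{-d}\log|s_V(rz)|\longrightarrow h_d(z)\qquad\text{locally in measure on }\C_+ .
\end{equation}
Then $N_V(r)\sim c_dr^d$.
\end{proposition}

\begin{proof}
Denote the left-hand side of \eqref{limit} by $u_r$. By \eqref{sup} the convergence holds in $L^1_{\rm loc}(\C_+)$. We first show that no mass is lost near the real axis.

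For a suitable $C$ the function $v=C-u_r$ is nonnegative and superharmonic on $\{\im z\ge0,\ 1/2\le|z|\le3\}$. Apply the mean value inequality to the circle of radius $\rho\in[0.1,0.2]$ centred at $\xi+i\rho$, and integrate over $0.7\le|\xi|\le2.2$. This gives
\[
\int_0^{2\rho}\int_{0.9\le|\xi|\le2}\frac{v(\xi+iy)}{\pi\sqrt{y(2\rho-y)}}\,d\xi\,dy\le\int_{0.7\le|\xi|\le2.2}v(\xi+i\rho)\,d\xi .
\]
After averaging over $\rho$, the right-hand side is bounded uniformly for large $r$. So the integral of $v$ over $\{0.9\le|\xi|\le2,\ 0<y<\delta\}$ is at most $C\sqrt\delta$ for $\delta\le0.1$. It follows that $u_r\to h_d$ in $L^1$ on the whole half-annulus $1\le|z|\le2$.

Put $\widetilde N(r)=\int_{r_0}^rn_{s_V}(t)\,dt/t$. By Lemma \ref{LemJensen} and \eqref{real}, the functions $t\mapsto r^{-d}\widetilde N(rt)$ converge to $c_dt^d/d$ in $L^1(1,2)$. They are monotone, so $\widetilde N(r)\sim c_dr^d/d$. Since $n_{s_V}$ is monotone as well, $n_{s_V}(r)\sim c_dr^d$. Finally, $N_V-n_{s_V}$ is bounded.
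\end{proof}

\section{A Neumann series for the partial wave amplitude}\label{SectSeries}

In this section and the next two, $V(\bx)=q(x)$ with $q\in L^\infty(0,1)$. Separation of variables in \eqref{I1} leads to the perturbed Bessel equations
\begin{equation}\label{Bessel}
-u''+\Bigl(\frac{\nu^2-1/4}{x^2}+q(x)\Bigr)u=\omega^2u,\qquad x\in(0,1].
\end{equation}
The regular solution $u_\nu(\omega,x)\sim x^{\nu+1/2}$, $x\to0$, is even and entire in $\omega$ \cite{KST}. Put
\[
\varphi=\frac{(\omega/2)^\nu}{\Gamma(\nu+1)}u_\nu(\omega,x),\qquad \varphi^0=\sqrt xJ_\nu(\omega x),\qquad \chi=\sqrt xH^{(1)}_\nu(\omega x).
\]
Then
\begin{equation}\label{Volterra}
\varphi(x)=\varphi^0(x)+\frac{i\pi}2\int_0^x\bigl(\varphi^0(x)\chi(t)-\chi(x)\varphi^0(t)\bigr)q(t)\varphi(t)\,dt .
\end{equation}
We introduce the Jost function and the amplitude
\[
F_\nu(\omega)=1+\frac{i\pi}2\int_0^1\chi\,q\,\varphi\,dx,\qquad B_\nu(\omega)=\int_0^1\varphi^0q\,\varphi\,dx .
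\]
The function $B_\nu$ is $\omega^{2\nu}$ times an even entire function. Equation \eqref{Volterra} can be rewritten as
\begin{equation}\label{LS}
(I+\cR V)\bigl[x^{(1-d)/2}\varphi Y_\alpha\bigr]=F_\nu e_\alpha .
\end{equation}
Therefore $\cE^tT_V\cE$ is diagonal with entries $B_\nu/F_\nu$, and
\begin{equation}\label{product}
s_V=\prod_{\nu\in\cL}S_\nu^{\mu_\nu},\qquad S_\nu=1-i\pi m\frac{B_\nu}{F_\nu},\qquad |S_\nu-1|\le C\|e_\alpha\|^2\quad\text{on }\Sigma .
\end{equation}

\begin{lemma}\label{LemJost}
There is $\nu_*\ge1$ such that, if $\im\omega\ge0$, $\omega\ne0$ and $\nu+|\omega|\ge\nu_*$, then
\[
|F_\nu(\omega)-1|\le\tfrac12,\qquad |B_\nu(\omega)|\le C\sup_{0<x\le1}x|J_\nu(\omega x)|^2 .
\]
\end{lemma}

\begin{proof}
Let $M=\frac\pi2\sup_{0<t\le x\le1}|\varphi^0(t)\chi(x)|$. We claim that $M\to0$ as $\nu+|\omega|\to\infty$. For fixed $\nu$, the asymptotics of the Bessel functions at zero and at infinity give $M\le C_\nu/|\omega|$.

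For large $\nu$ we use that $\frac{i\pi}2\varphi^0(t)\chi(x)$, $t\le x$, is the resolvent kernel of the Bessel operator $\mathcal H$ on the half-line. If $\im\omega^2>0$, this resolvent equals $i\int_0^\infty e^{i\tau\omega^2}e^{-i\tau\mathcal H}d\tau$. By Weber's integral \cite[\S13.31]{Watson}, the kernel of $e^{-i\tau\mathcal H}$ has modulus $\frac{\sqrt{xt}}{2\tau}|J_\nu(\frac{xt}{2\tau})|$. Hence
\[
M\le\frac12\int_0^\infty|J_\nu(y)|\frac{dy}y\le C\nu^{-1/3}.
\]
Here we used $|J_\nu(y)|\le(ey/2\nu)^\nu$ for $y\le\nu/2$, and Landau's bound $|J_\nu(y)|\le y^{-1/3}$ \cite{Landau} for $y>\nu/2$. The other values of $\omega$ follow by conjugation and continuity. This proves the claim.

Let $\Theta(x)=\sup_{t\le x}|\varphi^0(t)|$. Then $\frac\pi2|\chi(x)|\Theta(x)\le M$, so for $t\le x$
\[
\tfrac\pi2\bigl|\varphi^0(x)\chi(t)-\chi(x)\varphi^0(t)\bigr|\,\Theta(t)\le2M\Theta(x).
\]
Iteration of \eqref{Volterra} gives $|\varphi(x)|\le\Theta(x)e^{2M\|q\|_1}$. Therefore $|F_\nu-1|\le M\|q\|_1e^{2M\|q\|_1}$ and $|B_\nu|\le\Theta(1)^2\|q\|_1e^{2M\|q\|_1}$.
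\end{proof}

From now on we take $r_0\ge\nu_*$. The following representation is the counterpart for $B_\nu$ of the series of \cite{KTC}. We use Chebyshev instead of Legendre polynomials, so that the Bessel functions have integer orders.

\begin{theorem}\label{ThSeries}
For $\nu\in\cL$, $\nu\ge\nu_*$, and all $\omega\in\C$,
\begin{equation}\label{Neumann}
B_\nu(\omega)=\sum_{n=0}^\infty\beta_{\nu,n}J_{2\nu+2n}(2\omega),\qquad|\beta_{\nu,n}|\le C .
\end{equation}
The first coefficient is
\begin{equation}\label{beta0}
\beta_{\nu,0}=\frac{(2\nu)!}{4^\nu\Gamma(\nu+1)^2}\,\cA(\nu),\qquad \cA(\nu):=\int_0^1x^{\nu+1/2}q(x)u_\nu(0,x)\,dx .
\end{equation}
Moreover, for $\omega\ne0$,
\begin{equation}\label{majorant}
|B_\nu(\omega)|\le C(1+|\omega|)\,e^{2\Phi_\nu(\omega)} .
\end{equation}
\end{theorem}

\begin{proof}
By Lemma \ref{LemJost} and parity, $B_\nu$ has exponential type at most $2$. By the same lemma and Landau's bound, $|B_\nu(\omega)|\le C\min\{1,|\omega|^{-2/3}\}$ on the real line. The Paley--Wiener theorem gives
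\[
B_\nu(\omega)=\int_{-1}^1R_\nu(t)e^{2i\omega t}\,dt,\qquad\|R_\nu\|_{L^2}\le C .
\]
Since $B_\nu$ is $\omega^{2\nu}$ times an even function, the kernel $R_\nu$ has the parity of $2\nu$ and is orthogonal to all polynomials of degree less than $2\nu$. Insert the expansion
\[
e^{2i\omega t}=J_0(2\omega)+2\sum_{p\ge1}i^pJ_p(2\omega)\cos(p\arccos t),
\]
which converges uniformly in $t\in[-1,1]$. Only the terms with $p=2\nu+2n$ survive, and their coefficients are bounded by $2\|R_\nu\|_{L^1}$. This proves \eqref{Neumann}. Comparing the coefficients of $\omega^{2\nu}$ gives \eqref{beta0}.

Kapteyn's inequality \cite[\S8.7]{Watson} states that
\begin{equation}\label{Kapteyn}
|J_p(w)|\le e^{\Phi_p(w)},\qquad p=0,1,2,\dots,\quad w\in\C\setminus\{0\}.
\end{equation}
Hence $|B_\nu(\omega)|\le C\sum_ne^{2\Phi_{\nu+n}(\omega)}$. By \eqref{Phi} the terms of this sum do not increase, and for $n\ge2|\omega|$ each is at least four times the next. This gives \eqref{majorant}.
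\end{proof}

\section{Transmutation at zero energy and the first coefficient}

From now on the point $1$ belongs to the essential support of $q$. At $\omega=0$ the order $\nu$ becomes a spectral parameter, and a transmutation operator can be applied in this parameter. The function $A$ below is analogous to Simon's $A$-function \cite{Simon99}. For related results connecting large angular momenta with the radius of the support, see \cite{DaNi} and the references there.

\begin{proposition}\label{PropLaplace}
There is a function $A$ with $|A(\tau)|\le Ce^{-2\tau}$ such that
\[
\cA(\nu)=\int_0^\infty A(\tau)e^{-2\nu\tau}\,d\tau,\qquad\nu>0 .
\]
There is no interval $(0,\varepsilon)$ on which $A$ vanishes almost everywhere.
\end{proposition}

\begin{proof}
Put $x=e^{-t}$, $u_\nu(0,x)=\sqrt x\,v(t)$ and $Q(t)=e^{-2t}q(e^{-t})$. Then \eqref{Bessel} becomes $-v''+Qv=-\nu^2v$ on $(0,\infty)$, with $v\sim e^{-\nu t}$ at infinity. Also $\cA(\nu)=\int_0^\infty Q(t)e^{-\nu t}v(t)\,dt$.

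Since $|Q(t)|\le Ce^{-2t}$, we have
\[
v(t)=e^{-\nu t}+\int_t^\infty K(t,s)e^{-\nu s}\,ds,\qquad|K(t,s)|\le Ce^{-(t+s)},
\]
with $K$ independent of $\nu$. This is \cite[Lemma 3.1.1]{Marchenko}, whose proof by successive approximations does not require $Q$ to be real. Substitution gives the representation with
\[
A(\tau)=Q(\tau)+2\int_0^\tau K(t,2\tau-t)Q(t)\,dt .
\]
If $A=0$ on $(0,\varepsilon)$, then $|Q(\tau)|\le C\int_0^\tau|Q|$ there, and $Q=0$ on $(0,\varepsilon)$ by Gronwall's lemma. This contradicts the assumption on the support of $q$.
\end{proof}

The next statement is close to the theorem on bounded moments of Mikusi\'nski and Ryll-Nardzewski \cite{MR}. We prove it in the form we need.

\begin{proposition}\label{PropDensity}
There is a subset $\cN\subset\cL$ of density one such that $\nu^{-1}\log|\beta_{\nu,0}|\to0$ as $\nu\to\infty$ in $\cN$.
\end{proposition}

\begin{proof}
The factor in front of $\cA(\nu)$ in \eqref{beta0} is asymptotic to $(\pi\nu)^{-1/2}$, so it suffices to treat $\cA$. By Proposition \ref{PropLaplace}, $\cA$ extends to a bounded analytic function in $\re\zeta>0$ which is not identically zero. Multiplying it by a constant, we may assume that $|\cA|\le1$. Let $\zeta_j$ be its zeros. The canonical factorization gives, for $\nu>0$,
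\[
-\log|\cA(\nu)|=\sigma\nu+\sum_j\log\left|\frac{\nu+\bar\zeta_j}{\nu-\zeta_j}\right|+\int_\R\frac{\nu\,d\lambda(y)}{\nu^2+y^2}.
\]
Here $\sigma\ge0$, the function $e^{\sigma\zeta}\cA(\zeta)$ is bounded, $\lambda$ is a positive measure, and
\[
\epsilon(r):=\sum_j\frac{\re\zeta_j}{r^2+|\zeta_j|^2}+\int_\R\frac{d\lambda(y)}{r^2+y^2}
\]
is finite. By dominated convergence, $\epsilon(r)\to0$ as $r\to\infty$.

The function $e^{\sigma\zeta}\cA(\zeta)$ is bounded and has square integrable boundary values, so it belongs to the Hardy class $H^2$. By the Paley--Wiener theorem, $A=0$ on $(0,\sigma/2)$. Hence $\sigma=0$.

Let $r\ge1$, $\nu\in\cL\cap[r,2r]$, and let $D$ be the disc $|\zeta-3r/2|\le r$. If $\zeta_j\notin D$, then $|\nu-\zeta_j|\ge c(r+|\zeta_j|)$, and
\[
\log\left|\frac{\nu+\bar\zeta_j}{\nu-\zeta_j}\right|=\frac12\log\Bigl(1+\frac{4\nu\re\zeta_j}{|\nu-\zeta_j|^2}\Bigr)\le\frac{Cr\re\zeta_j}{r^2+|\zeta_j|^2}.
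\]
So these zeros and the integral together contribute at most $Cr\epsilon(r)$ for each $\nu$.

Each zero in $D$ adds at least $c/r$ to $\epsilon(r)$, so there are at most $Cr\epsilon(r)$ of them. Discard every $\nu$ at distance less than $1/2$ from such a zero. This removes at most $Cr\epsilon(r)$ values. For each $\zeta_j\in D$, its contribution summed over the remaining $\nu$ is at most $\sum_\nu\log(5r/|\nu-\zeta_j|)\le Cr$.

Thus the sum of $-\log|\cA(\nu)|$ over the remaining $\nu\in[r,2r]$ is at most $Cr^2\epsilon(r)$. Consequently
\[
0\le-\log|\cA(\nu)|\le r\sqrt{\epsilon(r)}
\]
for all but $O(r\sqrt{\epsilon(r)})$ values of $\nu\in\cL\cap[r,2r]$. Let $\cN$ consist of the values satisfying this inequality for $r=1,2,4,\dots$.
\end{proof}

\section{Asymptotics of the counting function}

We first pass from the single coefficient $\beta_{\nu,0}$ to the whole half-plane.

\begin{lemma}\label{LemChannel}
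As $\nu\to\infty$ in $\cN$,
\[
\nu^{-1}\log|S_\nu(\nu z)|\longrightarrow2[\Phi_1(z)]_+\qquad\text{in }L^1_{\rm loc}(\C_+).
\]
\end{lemma}

\begin{proof}
Let $\Omega=\C\setminus\{z\in\R:|z|\ge1\}$. The function
\[
\kappa(z)=\frac{z\,e^{\sqrt{1-z^2}}}{1+\sqrt{1-z^2}}
\]
is analytic in $\Omega$ and satisfies $|\kappa|=e^{\Phi_1}$. Its only zero is at the origin, where $\kappa(z)\sim ez/2$. By Theorem \ref{ThSeries}, $G_\nu(z)=B_\nu(\nu z)\kappa(z)^{-2\nu}$ is analytic in $\Omega$, and
\[
|G_\nu(z)|\le C(1+\nu|z|),\qquad G_\nu(0)=\frac{(2\nu/e)^{2\nu}}{(2\nu)!}\,\beta_{\nu,0}.
\]
Put $v_\nu=\nu^{-1}\log|G_\nu|$. By Stirling's formula and Proposition \ref{PropDensity}, $v_\nu(0)\to0$ along $\cN$. So every sequence of these functions has a subsequence converging in $L^1_{\rm loc}(\Omega)$ to a subharmonic function $v$ with $v\le0$ and $v(0)\ge0$. The origin is an interior point of the connected set $\Omega$, so $v\equiv0$.

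It follows that $\nu^{-1}\log|B_\nu(\nu z)|\to2\Phi_1(z)$ in $L^1_{\rm loc}(\C_+)$. Recall that $S_\nu=1-i\pi mB_\nu/F_\nu$ with $|F_\nu-1|\le1/2$. Hence $\nu^{-1}\log|S_\nu(\nu z)|$ converges locally in measure to $2\Phi_1$ where $\Phi_1>0$, and to $0$ where $\Phi_1<0$. The set $\Phi_1=0$ has area zero. These functions are subharmonic and locally uniformly bounded above, so the convergence holds in $L^1_{\rm loc}$.
\end{proof}

\begin{theorem}\label{ThMain}
Let $d\ge2$ and $V(\bx)=q(|\bx|)$, where $q$ is bounded, measurable, complex-valued, compactly supported and not zero almost everywhere. Let $a$ be the largest point of the essential support of $q$. Then
\[
N_V(r)=c_d\,a^dr^d+o(r^d),\qquad r\to\infty .
\]
When $a=1$, the relation \eqref{limit} holds.
\end{theorem}

\begin{proof}
Let $a=1$. By Proposition \ref{PropCount} it suffices to prove \eqref{limit}. Fix a compact set $\cK\subset\C_+$, put $C_0=10\max_{\cK}|z|$, and let
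\[
E_\nu(r)=\int_{\cK}\Bigl|\log|S_\nu(rz)|-2[\Phi_\nu(rz)]_+\Bigr|\,dA(z).
\]
We use three estimates, all for large $r$.

First, if $\nu>C_0r$, then $\Phi_\nu(rz)<0$ on $\cK$, and \eqref{ealpha} and \eqref{product} give $E_\nu(r)\le Ce^{-2\nu}$.

Second, $E_\nu(r)\le Cr$ for every $\nu$. To see this, note that $|S_\nu-1|\le1/2$ on $\Sigma\cap\R$ by \eqref{real}. On the semicircle $|\omega|=r_0$ no $S_\nu$ vanishes, and $|S_\nu-1|\le1/2$ there for all but finitely many $\nu$. So Lemma \ref{LemJensen} applies to $S_\nu$ with $L(t)\le C$, uniformly in $\nu$. Since the number of zeros is nonnegative,
\[
\int_0^\pi\log|S_\nu(te^{i\theta})|\,d\theta\ge-C\log t,\qquad t\ge2r_0 .
\]
Also $\log|S_\nu(\omega)|\le C+2|\omega|$ by \eqref{ealpha} and \eqref{product}. Hence $\int_0^\pi\bigl|\log|S_\nu(te^{i\theta})|\bigr|\,d\theta\le Ct$. Together with $\Phi_\nu(\omega)\le|\omega|$, this gives the estimate.

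Third, fix $\delta>0$. If $\delta r\le\nu\le C_0r$, the sets $(r/\nu)\cK$ stay in one compact subset of $\C_+$. By Lemma \ref{LemChannel} and homogeneity, $E_\nu(r)=o(r)$ uniformly over such $\nu\in\cN$.

The orders $\nu\le C_0r$ not covered by the third estimate have total multiplicity at most $(C\delta^{d-1}+o(1))r^{d-1}$, because $\cN$ has density one. Therefore
\[
\limsup_{r\to\infty}r^{-d}\sum_{\nu\in\cL}\mu_\nu E_\nu(r)\le C\delta^{d-1}.
\]
Since $\delta$ is arbitrary, this upper limit is zero. Finally,
\[
r^{-d}\sum_{\nu\in\cL}2\mu_\nu[\Phi_\nu(rz)]_+=\frac2r\sum_{\nu\in\cL}\frac{\mu_\nu}{r^{d-2}}\,[\Phi_{\nu/r}(z)]_+
\]
converges to $h_d(z)$ uniformly on $\cK$, as a Riemann sum. By \eqref{product}, this proves \eqref{limit} in $L^1(\cK)$.
\end{proof}

\begin{remark}
Applying the Laplacian to \eqref{limit}, which holds in $L^1_{\rm loc}$, gives the limiting distribution as well. If $e^{im\pi}\omega_j$ are the resonances on the chosen sheet and $a=1$, then $r^{-d}\sum_j\delta_{\omega_j/r}\to\frac1{2\pi}\Delta h_d$ vaguely in $\C_+$. For odd $d$ this is the distribution found in \cite{C12,DN} for potentials which obey the Weyl law.
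\end{remark}

\section{Potentials radial only in an outer layer}

Under a quantitative condition near the boundary of the support, the interior of the potential can be arbitrary.

\begin{theorem}\label{ThLayer}
Let $d\ge2$, $0<b<a$, and let $V\in L^\infty(\R^d;\C)$ vanish for $|\bx|>a$. Suppose that $V(\bx)=q(|\bx|)$ for $b<|\bx|<a$, where $q$ is real and either $q\ge0$ or $q\le0$. Suppose also that for some $p>0$ and all small $\tau>0$
\begin{equation}\label{flat}
\int_{a-\tau}^a|q(x)|\,dx\ge\exp(-\tau^{-p}).
\end{equation}
Then $N_V(r)=c_da^dr^d+o(r^d)$.
\end{theorem}

\begin{proof}
A dilation preserves \eqref{flat} if $p$ is increased, so let $a=1$. Write $V=V_0+W$, where $W$ is the restriction of $V$ to $|\bx|\le b$. The symbols $F_\nu$, $B_\nu$ and $S_\nu$ refer to the radial potential $V_0$. Fix a closed disc $\cK\subset\C_+$ containing $i$, and put $C_0=10\max_{\cK}|z|$. Every compact subset of $\C_+$ lies in such a disc. We show that $s_V(rz)/s_{V_0}(rz)\to1$ in measure on $\cK$. Then Theorem \ref{ThMain} for $V_0$ gives \eqref{limit} for $V$, and Proposition \ref{PropCount} finishes the proof.

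We need two tools. The first is Neumann's formula $J_\nu(w)^2=\frac2\pi\int_0^{\pi/2}J_{2\nu}(2w\cos\theta)\,d\theta$ \cite[\S5.43]{Watson}. With \eqref{Kapteyn} and \eqref{Phi} it gives, for all $\nu\in\cL$,
\begin{equation}\label{decay}
|J_\nu(\omega x)|^2\le e^{2\Phi_\nu(\omega)-2(1-x)\im\omega},\qquad0<x\le1 .
\end{equation}
In particular $|S_\nu-1|\le Ce^{2\Phi_\nu}$ on $\Sigma$.

The second is Cartan's estimate \cite[Lecture 11]{Levin}. Let $D\Subset D'$ be concentric discs, and let $f$ be analytic in $D'$ with $|f|\le e^{L}$ and $\sup_D|f|\ge e^{-L}$, where $L>0$. Then, for $\lambda>0$, the set where $|f|<e^{-\lambda L}$ occupies at most a fraction $Ce^{-c\lambda}$ of the area of $D$. The constants depend only on the ratio of the radii. We always take $\lambda=\log^2r$.

\emph{Step 1: the imaginary axis.} Let $\gamma=1/(p+1)$. At $\omega=ir$ we have
\[
T_{V_0}=\pm|V_0|^{1/2}\bigl(I\pm|V_0|^{1/2}\cR|V_0|^{1/2}\bigr)^{-1}|V_0|^{1/2}.
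\]
The operator $|V_0|^{1/2}\cR|V_0|^{1/2}$ is self-adjoint with norm $O(r^{-2})$, and $e_\alpha$ is a constant multiple of a real function. Hence, for large $r$,
\[
|S_\nu(ir)-1|\ge\int_b^1|q(x)|\,I_\nu(rx)^2\,x\,dx .
\]
The uniform asymptotics of $I_\nu$ \cite[Chap.~10, \S7]{Olver}, and its usual asymptotics for bounded $\nu$, give $I_\nu(y)\ge c(\nu+y)^{-1/2}e^{\Phi_\nu(iy)}$ for $y\ge1$. Let $\nu\le C_0r$ and $\tau=r^{-\gamma}$. By \eqref{Phi}, $\Phi_\nu(irx)\ge\Phi_\nu(ir)-Cr\tau$ for $1-\tau\le x\le1$. Since $r\tau=\tau^{-p}=r^{1-\gamma}$, condition \eqref{flat} gives
\begin{equation}\label{anchor}
|S_\nu(ir)-1|\ge\exp\bigl(2\Phi_\nu(ir)-Cr^{1-\gamma}\bigr),\qquad\nu\le C_0r .
\end{equation}

\emph{Step 2: a lower bound for all orders at once.} Put $\eta=r^{-\gamma/2}$. We claim that, for $z\in\cK$ outside a set of area $o(1)$,
\begin{equation}\label{all}
|S_\nu(rz)|\ge\exp\bigl(2[\Phi_\nu(rz)]_+-C\eta r\log^2r\bigr)\qquad\text{for all }\nu\le C_0r .
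\end{equation}

Fix $\nu\le C_0r$. Let $\phi_\nu$ be analytic in $\C_+$ with real part $\Phi_\nu$. The function $(S_\nu(rz)-1)e^{-2\phi_\nu(rz)}$ is bounded by $C$ on a fixed disc slightly larger than $\cK$. By \eqref{anchor} and Cartan's estimate,
\[
|S_\nu(rz)-1|\ge e^{2\Phi_\nu(rz)-\eta r}
\]
on $\cK$, outside a set of area $Ce^{-c\log^2r}$. This gives \eqref{all} at the nonexceptional points where $\Phi_\nu(rz)\ge\eta r$.

To treat the other points, cover $\cK$ by $O(\eta^{-2})$ discs of radius $\eta$. Suppose one of them contains a point $z_1\in\cK$ with $\Phi_\nu(rz_1)<\eta r$. Put $z_2=(1-C_1\eta)z_1$, where $C_1=2/\min_{\cK}\im z$. By \eqref{Phi}, $\Phi_\nu(rz_2)\le-\eta r$, so $|S_\nu(rz_2)|\ge1/2$. Let $D$ be a disc of radius $C\eta$, centred at $z_2$, which contains the given small disc. Near $\cK$ the gradient of $z\mapsto\Phi_\nu(rz)$ has modulus $|\nu^2-r^2z^2|^{1/2}/|z|\le Cr$. Hence both $\Phi_\nu(rz)$ and $\log|S_\nu(rz)|$ are at most $C\eta r$ on the double of $D$. Cartan's estimate gives \eqref{all} on $D$, outside a set of area $Ce^{-c\log^2r}$.

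Summing over the discs and over $\nu$, the total exceptional area is $O(r\eta^{-2}e^{-c\log^2r})=o(1)$. This proves the claim.

\emph{Step 3: comparison of the determinants.} Let $\cR_{V_0}=(I+\cR V_0)^{-1}\cR$. The resolvent identity gives
\[
T_V-T_{V_0}=(I+V_0\cR)^{-1}\,T'\,(I+\cR V_0)^{-1},\qquad T'=W(I+\cR_{V_0}W)^{-1}.
\]
For large $|\omega|$ the operator $T'$ is uniformly bounded. Its Neumann expansion shows that it is unchanged when multiplied on either side by the indicator $\mathbf 1_b$ of $\{|\bx|\le b\}$.

Put $\Psi=\mathbf 1_b(I+\cR V_0)^{-1}\cE$. Since $V_0=0$ for $|\bx|\le b$, we have $\varphi=\varphi^0$ there. By \eqref{LS}, the columns of $\Psi$ are $\psi_\alpha=\mathbf 1_be_\alpha/F_\nu$. Lemma \ref{LemJost} and \eqref{decay} give
\[
\|\psi_\alpha\|^2\le4e^{2\Phi_\nu(\omega)-2(1-b)\im\omega}.
\]
Let $\mathcal S=I-i\pi m\,\cE^tT_{V_0}\cE$, the diagonal operator with entries $S_\nu$. Wherever it is invertible,
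\[
\frac{s_V}{s_{V_0}}=\det\bigl(I-i\pi m\,T'\Psi\mathcal S^{-1}\Psi^t\bigr),\qquad
\|\Psi\mathcal S^{-1}\Psi^t\|_{\rm tr}\le\sum_\alpha\frac{\|\psi_\alpha\|^2}{|S_\nu|}.
\]
Take $\omega=rz$ with $z\in\cK$ satisfying \eqref{all}. The terms with $\nu\le C_0r$ contribute at most $Cr^{d-1}\exp(-cr+C\eta r\log^2r)$, which tends to zero. For $\nu>C_0r$ we have $|S_\nu|\ge1/2$ and $\|\psi_\alpha\|^2\le4e^{-2\nu}$, so the sum of these terms also tends to zero. Thus $s_V/s_{V_0}\to1$ uniformly outside a subset of $\cK$ of area $o(1)$.
\end{proof}

\section{Examples}

\begin{example}
Theorem \ref{ThMain} gives $N_V(r)\sim c_dr^d$ for each of the following profiles on $[0,1)$, extended by zero:
\[
q_1(x)=\exp\Bigl(-\frac1{1-x^2}\Bigr),\qquad q_2(x)=q_1(x)\sin\frac1{1-x^2},\qquad q_3=\mathbf 1_P .
\]
Here $P\subset[0,1]$ is any Cantor set having positive measure in every neighbourhood of $1$. The first two potentials belong to $C_c^\infty(\R^d)$, and the second changes sign infinitely often. The theorem also shows that the resonances of a radial potential determine the radius of its support.
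\end{example}

\begin{example}
Let $d\ge3$ be odd and let $W$ be one of the potentials without resonances constructed in \cite{C06}, supported in $|\bx|\le b$. For every $a>b$ and every real $\varepsilon\ne0$, Theorem \ref{ThLayer} shows that $W+\varepsilon\mathbf 1_{\{b<|\bx|<a\}}$ has $(c_d+o(1))a^dr^d$ resonances of modulus at most $r$. The shell may be arbitrarily thin and arbitrarily weak.
\end{example}

\begin{example}
Let $W$ be any smooth function with compact support in the open unit ball. Then $W(\bx)+\varepsilon q_1(|\bx|)$ satisfies the hypotheses of Theorem \ref{ThLayer}, with $p=2$, for every real $\varepsilon\neq0$. Hence the potentials obeying \eqref{I2} with $a=1$ are dense, in the $C^\infty$ topology, among all smooth potentials supported in the closed unit ball. The same holds within the class of real potentials.
\end{example}

\end{document}
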